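\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremintr}{Theorem}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\Qb{\overline{\mathbb{Q}}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\covol}{covol}

\begin{document}

\title{On the number of solutions of linear equations\\ in singular moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A linear equation in $n$ roots of unity has a number of non-degenerate solutions which is explicitly bounded in terms of $n$ alone. We prove the analogue for singular moduli: for arbitrary complex coefficients there are at most $n^{O(n)}$ non-degenerate solutions. The bound is effective, and it is optimal up to the constant in the exponent. We also bound the number of maximal special subvarieties of all linear varieties and of a dense open family of hypersurfaces, and we give a height bound that does not depend on the field of definition. The main tool is an estimate showing that two singular moduli are rarely large at the same embedding, unless an isogeny of small degree links them.
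\end{abstract}

\section{Introduction}

A classical problem asks for the number of solutions of
\[ a_1\zeta_1+\cdots+a_n\zeta_n=1 \]
in roots of unity such that no subsum on the left vanishes. Rational coefficients were treated by Mann \cite{Mann} and Conway--Jones \cite{CJ}. For complex coefficients, Schlickewei \cite{Sch} gave an explicit bound depending only on $n$, and Evertse \cite{Ev} improved it to $(n+1)^{3(n+1)^2}$.

The modular counterparts of roots of unity are the \emph{singular moduli}, the $j$-invariants of elliptic curves with complex multiplication. We study the equation
\begin{equation}\label{main}
a_1x_1^{\delta}+\cdots+a_nx_n^{\delta}=b,\qquad a_1,\dots,a_n,b\in\C,\quad \delta\in\Z_{\geq1},
\end{equation}
in singular moduli $x_1,\dots,x_n$. The basic case is $\delta=1$. Some solutions must be discarded: for example, $x_1-x_2+x_3=0$ has the solution $(x,x,0)$ for every singular modulus $x$. We call a solution \emph{degenerate} if there is a non-empty set $I$ of indices such that $\sum_{i\in I}a_i=0$ and the $x_i$ with $i\in I$ are all equal. Our first result is the following.

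\begin{theoremintr}[Corollary \ref{cor-eq}, Uniform bound for the number of solutions]\label{A}
Equation \eqref{main} has at most $(cn)^{2500n}$ non-degenerate solutions in singular moduli, where $c$ is an effectively computable absolute constant.
\end{theoremintr}

There can be $n!$ non-degenerate solutions (Remark \ref{optimal}). Hence the logarithm of the maximal number has exact order $n\log n$. We have not tried to optimize the constant $2500$.

Theorem \ref{A} is a quantitative case of the Andr\'e--Oort conjecture. A \emph{special point} of $\C^n$ is a point whose coordinates are singular moduli. A \emph{special subvariety} is an irreducible component of a variety defined by equations $\Phi_N(X_i,X_l)=0$ and $X_i=\xi$, where $\Phi_N$ is a modular polynomial and $\xi$ is a singular modulus. It is called \emph{linear} if it can be defined by equations $X_i=X_l$ and $X_i=\xi$. The following theorem is due to Andr\'e for $n=2$ and to Pila in general.

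\begin{theoremintr}[\cite{An,Pi}]\label{B}
A subvariety of $\C^n$ contains only finitely many maximal special subvarieties.
\end{theoremintr}

Together with Scanlon's automatic uniformity \cite{Sc}, Theorem \ref{B} shows that some bound depending on $n$ and $\delta$ exists in Theorem \ref{A}, but it gives no rate of growth. For $n=2$ and $\delta=1$, Bilu, Luca and Masser \cite{BLM} showed that only finitely many non-special lines contain three special points.

Effective forms of Theorem \ref{B} were obtained for curves by K\"uhne \cite{Ku1} and Bilu--Masser--Zannier \cite{BMZ}, for linear varieties by Bilu--K\"uhne \cite{BK}, and for the hypersurfaces described below by Binyamini \cite{Bi}. Their bounds depend on the height of the coefficients and on the degree of a number field containing them. Recently Fowler \cite{Fo} removed the dependence on the height for a class of hypersurfaces of arbitrary dimension. These results bound the discriminants of the solutions. Such a bound cannot be uniform in all complex coefficients, because every special point lies on a hyperplane $X_1+\cdots+X_n=b$. So we have to count the solutions without bounding them.

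Following \cite{Bi}, we call a polynomial $P$ \emph{degree non-degenerate} (dnd) if $\deg_{X_i}P=\deg P$ for every variable $X_i$ that occurs in $P$. We call it \emph{hereditarily dnd} (hdnd) if it is dnd and remains so after any identification of variables. Constants and linear polynomials are hdnd, and so is a general polynomial of any given degree.

\begin{theoremintr}[Theorem \ref{thm-hdnd} and Corollary \ref{cor-lin}]\label{C}
Let $P\in\C[X_1,\dots,X_n]$ be hdnd of degree $\delta\geq1$, with at most $m$ terms. Then the hypersurface $P=0$ has at most $(cm\delta)^{2500n}$ maximal special subvarieties. Every linear subvariety of $\C^n$ has at most $(cn)^{2500n}$ maximal special subvarieties. Here $c$ is absolute and effective.
\end{theoremintr}

For algebraic coefficients we also get a bound for the solutions in which the field of definition does not appear. Let $h$ be the absolute logarithmic Weil height, and let $h(P)$ be the projective height of the vector of coefficients of $P$.

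\begin{theoremintr}[Theorem \ref{thm-height}]\label{D}
Let $P\in\Qb[X_1,\dots,X_n]$ be dnd with at most $m$ terms, and suppose that every variable occurs in $P$. If $x_1,\dots,x_n$ are pairwise distinct singular moduli with $P(x_1,\dots,x_n)=0$, then
\[ \max_i h(x_i)\leq c\,n^{82}\bigl(h(P)+\log 2m\bigr), \]
where $c$ is absolute and effective.
\end{theoremintr}

The proofs in \cite{BK,Bi} pass to one embedding at which a coordinate of largest discriminant dominates the others. We average over all embeddings instead. In every solution with distinct coordinates of large discriminant, we find a coordinate $x_i$ which dominates on a set of embeddings carrying a definite part of its height. On this set, the coefficient of $X_i^\delta$ must be small compared with the other coefficients. The main ingredient is that the sets belonging to different values of $x_i$ are almost disjoint, apart from isogenies of small degree. Thus many values of $x_i$ force the height of the equation to be large. On the other hand, as in \cite{Sch,Ev}, the coefficients can be replaced by determinants formed from a few solutions, and these have controlled height.

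As in \cite{Ku2,BK,Bi}, we use Tatuzawa's theorem and the near disjointness of ring class fields of different quadratic fields. We need neither Theorem \ref{B} nor the recent zero-free half-plane for Dirichlet $L$-functions \cite{OAI}.

In Section 2 we describe the part of the height of a singular modulus that comes from deep in the cusp. Section 3 compares two singular moduli. In Section 4 we find the dominant coordinate and prove Theorem \ref{D}, and in Section 5 we prove Theorems \ref{A} and \ref{C}. The last section discusses other hypersurfaces.

\section{Singular moduli near the cusp}

All implied constants in this paper are absolute and effective. We fix $\Qb\subset\C$ and give $G=\Gal(\Qb/\Q)$ its Haar probability measure. For standard facts on orders and ring class fields we refer to \cite{Cox}.

A singular modulus $x$ is an algebraic integer. We write $K_x$ for its CM field, and $f_x$ and $D_x$ for the conductor and discriminant of its order. The singular moduli of discriminant $D$ form one Galois orbit. They correspond bijectively to the $h_D$ reduced primitive forms of discriminant $D$, and $h_D\leq |D|$. If $x=j(\Lambda)$ for a lattice $\Lambda\subset\C$, put
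\[ y(x)=\frac{\covol(\Lambda)}{\min_{0\neq\lambda\in\Lambda}|\lambda|^2}=\frac{\sqrt{|D_x|}}{2a(x)}, \]
where $a(x)\leq\sqrt{|D_x|/3}$ is the first coefficient of the reduced form. Thus $y(x)$ is the imaginary part of the corresponding point of the standard fundamental domain, and
\begin{equation}\label{size}
y(x)\geq \sqrt3/2,\qquad \log^+|x|=2\pi y(x)+O(1)
\end{equation}
by the Fourier expansion of $j$. Define functions on $G$ by $y_x(\sigma)=y(\sigma x)$ and $a_x(\sigma)=a(\sigma x)$. By \eqref{size} we have $h(x)\ll\int_G y_x$.

\begin{definition}
Let $D=D_x$ and $z\geq 2$. Put
\[ A_x=\{\sigma\in G: a_x(\sigma)\leq |D|^{1/100}\},\quad A_x(z)=\{\sigma\in A_x: a_x(\sigma)\text{ has no prime factor}\leq z\}. \]
With $\chi_D$ the Kronecker symbol, put
\[ L_p=\frac{p+1}{p-\chi_D(p)},\qquad E=\prod_{p\leq |D|}L_p,\qquad w(x)=\frac{\sqrt{|D|}\,E}{h_D}. \]
We call $w(x)$ the weight of $x$. Note that $1\leq L_p\leq\frac{p+1}{p-1}\leq3$.
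\end{definition}

\subsection{An idelic description}

Let $x$ and $x'$ have the same CM field $K$, and let $\cO$ be the order of $x$. All our statements are invariant under simultaneous conjugation of $x$ and $x'$. So we may assume that $x=j(\cO)$ and $x'=j(\Lambda')$ with $\Lambda'\subset K$. A hat denotes the tensor product with $\widehat\Z$.

The Artin map identifies the compact group $\widehat K^\times/K^\times$ with $\Gal(K^{\rm ab}/K)$. By the main theorem of complex multiplication \cite[Theorem 5.7]{Sh}, the element $t\in\widehat K^\times$ sends $j(\Lambda)$ to $j(t^{-1}\Lambda)$ for every lattice $\Lambda\subset K$. Complex conjugation does not change $y$. Hence we may regard $y_x$ and $y_{x'}$ as functions of $t$, and compute integrals of functions of them on $\widehat K^\times/K^\times$ instead of $G$. Let $d^\times t$ be the Haar measure on $\widehat K^\times$ giving this quotient volume $1$. Then $\widehat\cO^\times$ has volume $|\cO^\times|/h_D$.

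Let $N(t)\in\Q_{>0}$ be the norm of the ideal attached to $t$, so that $\covol(t^{-1}\Lambda)=\covol(\Lambda)/N(t)$. For $t\in\widehat\cO\cap\widehat K^\times$ we have $N(t)=[\widehat\cO:t\widehat\cO]$. We say that $t$ is \emph{primitive} in $\widehat\Lambda$ if $t_p\in\Lambda_p\setminus p\Lambda_p$ for all $p$. This holds exactly when $1$ is a primitive vector of $t^{-1}\Lambda$. Put
\[ \cP=\{t\in\widehat K^\times: t\text{ is primitive in }\widehat\cO\},\qquad \cP_0=\{t\in\cP:N(t)\leq|D|^{1/100}\}, \]
and
\[ d\nu=\frac{h_D}{|\cO^\times|}\cdot\frac{d^\times t}{N(t)}. \]
The measure $\nu$ is the restricted product of the \emph{additive} Haar measures $\nu_p$ on $K_p$, normalized by $\nu_p(\cO_p^\times)=1$. The ring $\cO/p\cO$ has $p^2-1$ non-zero elements and $(p-1)(p-\chi_D(p))$ units. Therefore
\begin{equation}\label{local}
\nu_p(\cO_p\setminus p\cO_p)=L_p,\qquad \nu_p(\cO_p)\leq4.
\end{equation}

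\begin{lemma}\label{unfold}
\begin{itemize}
\item[(i)] We have $\int_G y_x\leq 3w(x)$. In particular, $w(x)>1/4$ and $h(x)\ll w(x)$.
\item[(ii)] Suppose $|D|>4$. For $t\in\cP_0$ we have $a_x(t)=N(t)$ and $y_x(t)=\covol(t^{-1}\cO)$, and every class with $a_x\leq|D|^{1/100}$ is represented in $\cP_0$. If $\varphi\geq0$ is a function of $y_x$ and $y_{x'}$, then
\[ \int_{A_x}\varphi\, y_x=\frac{w(x)}{2E}\int_{\cP_0}\varphi\,d\nu. \]
\end{itemize}
\end{lemma}

\begin{proof}
Every class has a representative $t$ such that $1$ is a shortest vector of $t^{-1}\cO$. For this representative, $t\in\cP$, $y_x(t)=\covol(t^{-1}\cO)$ and $N(t)=a_x(t)\leq|D|$. Moreover,
\[ \covol(t^{-1}\cO)\,d^\times t=\frac{|\cO^\times|\,w(x)}{2E}\,d\nu. \]
If $t\in\cP$ and $N(t)\leq|D|$, then $t_p\in\cO_p^\times$ for all $p>|D|$. By \eqref{local}, these $t$ have $\nu$-measure at most $E$. Since $|\cO^\times|\leq6$, we get (i).

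Now let $|D|>4$ and $t\in\cP_0$. Then $t^{-1}\cO=\Z+\Z\tau$ with $\operatorname{Im}\tau\geq|D|^{49/100}/2>1$, so $\pm1$ are the only shortest vectors of this lattice. Hence $\cP_0$ covers the classes with $a_x\leq|D|^{1/100}$ exactly twice. Since $|\cO^\times|=2$, we get (ii).
\end{proof}

\subsection{Estimates for the weight}

We use the following form of Tatuzawa's theorem.

\begin{theorem}[\cite{Ta}]\label{tat}
There is an imaginary quadratic field $K_*$ such that $h_d\gg|d|^{49/100}$, with an effective constant, for the discriminant $d$ of every imaginary quadratic field other than $K_*$.
\end{theorem}

We fix such a field $K_*$. None of our constants depends on it.

\begin{lemma}\label{weight}
\begin{itemize}
\item[(i)] If $K_{x'}=K_x$ and $f_{x'}\leq f_x$, then $w(x')\leq w(x)$.
\item[(ii)] We have $w(x)\ll|D_x|$. If $K_x\neq K_*$, then $h_{D_x}\gg|D_x|^{48/100}$.
\end{itemize}
\end{lemma}

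\begin{proof}
Write $D=D_x=f^2d$, with $d$ the discriminant of $K=K_x$. The formula
\[ h_D=\frac{h_d\,f}{[\cO_K^\times:\cO^\times]}\prod_{p\mid f}\Bigl(1-\frac{\chi_d(p)}p\Bigr) \]
gives
\[ w(x)=[\cO_K^\times:\cO^\times]\,\frac{\sqrt{|d|}}{h_d}\prod_{p\leq f^2|d|}\frac{p+1}{p-\chi_d(p)}. \]
This is non-decreasing in $f$, which proves (i). By Mertens' theorem the product is $O(\log^2|D|)$, so $w(x)\ll|D|$. If $K\neq K_*$, then Theorem \ref{tat} gives $w(x)\ll|D|^{1/50}$, and we conclude using $h_D\geq\sqrt{|D|}/w(x)$.
\end{proof}

The set $A_x(z)$ usually has very small measure. Nevertheless it carries a large part of the height.

\begin{lemma}\label{mass}
If $|D_x|>4$ and $z\geq2$, then $\displaystyle\int_{A_x(z)}y_x\gg \frac{w(x)}{(\log z)^2}$.
\end{lemma}

\begin{proof}
Write $\cO=\Z+\Z\omega$. Suppose that $t_p=u+v\omega\in\cO_p\setminus p\cO_p$ has norm divisible by $p^k$, with $k\geq1$. Then $v$ is a unit, and $u/v$ is a root modulo $p^k$ of a fixed monic quadratic polynomial. So $u/v$ is within $p^{-k/2}$ of one of its two roots in $\Qb_p$, and therefore lies in one of at most two residue classes modulo $p^{\lceil k/2\rceil}$. By \eqref{local}, these $t_p$ have measure at most $8p^{-\lceil k/2\rceil}$. Summing over $k$, we see that the integral of the valuation of the norm over $\cO_p\setminus p\cO_p$ is at most $16/(p-1)$.

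Choose $c_1\geq1$ with $\sum_{p\leq Z}\frac{16\log p}{p-1}\leq c_1\log Z$ for all $Z\geq1$, and take $Z=|D|^{1/(200c_1)}$. Let $\cP_1$ be the set of $t\in\cP$ such that $t_p\in\cO_p^\times$ unless $z<p\leq Z$. By Mertens' theorem,
\[ \nu(\cP_1)=\prod_{z<p\leq Z}L_p\geq E\prod_{p\leq z}L_p^{-1}\prod_{Z<p\leq|D|}L_p^{-1}\gg\frac{E}{(\log z)^2}. \]
The mean value of $\log N(t)$ on $\cP_1$ is at most $c_1\log Z=\frac1{200}\log|D|$. By Markov's inequality, $\nu(\cP_1\cap\cP_0)\geq\nu(\cP_1)/2$. For $t\in\cP_1$, the integer $N(t)$ has no prime factor $\leq z$. The assertion now follows from Lemma \ref{unfold}(ii).
\end{proof}

\section{Pairs of singular moduli}

In this section we bound $y_{x'}$ on $A_x$ for a second singular modulus $x'$. We write $D=D_x$, $f=f_x$ and $f'=f_{x'}$, and we let $\cO$ and $\cO'$ be the two orders.

\subsection{Different CM fields}

The bound for the intersection of two ring class fields in the next proof is known; see \cite{Ed} and \cite[\S2.3]{Bi}. We include the short argument.

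\begin{lemma}\label{diff}
If $K_x\neq K_*$ and $K_{x'}\neq K_x$, then $\displaystyle\int_{A_x}y_{x'}\ll|D|^{-1/4}w(x')$.
\end{lemma}

\begin{proof}
Let $H$ and $H'$ be the ring class fields of $\cO$ and $\cO'$, and let $F=H\cap H'$. Choose $\theta\in G$ which is trivial on $K_{x'}$ and non-trivial on $K_x$. Let $\sigma\in\Gal(\Qb/K_xK_{x'})$. Then $\theta\sigma\theta^{-1}$ acts on $H$ as $\sigma^{-1}$, since $H/\Q$ is generalized dihedral. It acts on $H'$ as $\sigma$, since $H'/K_{x'}$ is abelian.

Hence the image of $\Gal(\Qb/K_xK_{x'})$ in $\Gal(F/\Q)$ is killed by $2$. This image has index at most $4$ and is a subquotient of $\Pic(\cO)$. By genus theory,
\[ [F:\Q]\leq4\,|\Pic(\cO)[2]|\ll 2^{\omega(|D|)}\ll|D|^{1/10}, \]
where $\omega$ counts prime factors.

At most $2|D|^{1/50}$ reduced forms of discriminant $D$ have first coefficient at most $|D|^{1/100}$. So $A_x$ has measure $O(|D|^{-46/100})$ by Lemma \ref{weight}(ii). Finally, $\Gal(HH'/\Q)$ has index $[F:\Q]$ in $\Gal(H/\Q)\times\Gal(H'/\Q)$. By positivity,
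\[ \int_{A_x}y_{x'}\leq[F:\Q]\cdot\int_{A_x}1\cdot\int_Gy_{x'}\ll|D|^{-36/100}w(x').\qedhere \]
\end{proof}

\subsection{The same CM field}

Now let $K_x=K_{x'}=K$, and keep the notation of \S2.1. We first follow a primitive vector through an isogeny. Let $M\supset\cO$ be a lattice with $M/\cO$ cyclic of order $q$. Choose a basis $e_1,e_2$ of $\cO$ with $M=\Z e_1/q+\Z e_2$, and write $t\in\cP$ as $\alpha_1e_1+\alpha_2e_2$ with $\alpha_1,\alpha_2\in\widehat\Z$.

There is a unique $u\in\Q_{>0}$ such that $t$ is primitive in $u\widehat M$. It is given by $v_p(u)=\min\{v_p(q\alpha_1),v_p(\alpha_2)\}$. At each $p$ one of $\alpha_1,\alpha_2$ is a unit, so $u$ is an integer, and
\begin{equation}\label{u}
u\mid q,\qquad u\mid\alpha_2,\qquad \covol(ut^{-1}M)=\frac{u^2}{q}\covol(t^{-1}\cO).
\end{equation}

\begin{lemma}\label{near}
Suppose that $x\neq x'$, that $f'\leq f$, and that $x$ and $x'$ are linked by an isogeny of degree at most $z$. If $z\geq2$ and $|D|\geq z^8$, then $y_{x'}\leq(1-1/z)\,y_x$ on $A_x(z)$.
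\end{lemma}

\begin{proof}
We have $x'=j(M)$ with $M$ as above and $q\leq z$. Take $t\in\cP_0$ such that $a=N(t)$ has no prime factor $\leq z$, and let $\Lambda=ut^{-1}M$. The vector $1$ is primitive in $\Lambda$, and $\covol(\Lambda)\geq y_x(t)/z>1$. Hence $1$ is a shortest vector and $y_{x'}(t)=\covol(\Lambda)$. With $a'=[\Lambda:\cO']$ we obtain
\[ \frac{y_{x'}(t)}{y_x(t)}=\frac{u^2}{q}=\frac{f'}{f}\cdot\frac{a}{a'}. \]
For $p\nmid q$ we have $\Lambda_p=(t^{-1}\cO)_p$ and $\cO'_p=\cO_p$, so $v_p(a')=v_p(a)$. Since $a$ is coprime to $q$, it follows that $a\mid a'$. Thus $u^2\leq q$.

If equality held, we would have $\cO'=\cO$ and $a'=a$. Then $\Lambda_p=\cO_p=(t^{-1}\cO)_p$ for $p\mid q$ as well, so $\Lambda=t^{-1}\cO$ and $x'=x$. Therefore $u^2/q\leq1-1/q\leq1-1/z$.
\end{proof}

The next estimate is the main one. It is essential that no factor growing with $|D|$ appears in it.

\begin{proposition}\label{far}
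Let $R\geq2$. Suppose that $f'\leq f$, that $|D|\geq R^{40}$, and that $x$ and $x'$ are not linked by any isogeny of degree at most $R^5$. Then
\[ \int_{A_x}\min\{y_x,y_{x'}\}\ll\frac{w(x)}{R}. \]
\end{proposition}

\begin{proof}
The part where $y_{x'}\leq y_x/R$ contributes at most $3w(x)/R$. By Lemma \ref{unfold}(ii), it remains to show that
\[ B=\{t\in\cP_0: y_{x'}(t)>y_x(t)/R\} \]
satisfies $\nu(B)\ll E/R$. For each $t\in B$ choose a shortest vector $\gamma\in K^\times$ of $t^{-1}\Lambda'$. Then $t$ is primitive in $\gamma^{-1}\widehat{\Lambda'}$, and $y_{x'}(t)=\covol(\gamma^{-1}t^{-1}\Lambda')$. We call the class of $\gamma$ in $K^\times/\Q^\times$ the \emph{type} of $t$.

\emph{Step 1: the measure of one type.} For a fixed type, the lattices $\gamma^{-1}\Lambda'$ are rational multiples of one lattice $M\supset\cO$ with $M/\cO$ cyclic. Let $q$ be the order of this quotient. Since $j(M)=x'$, we have $q>R^5$. For $t\in B$ of this type, $\gamma^{-1}\Lambda'=uM$ with $u$ as in \eqref{u}, and $u^2/q>1/R$.

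For $k\geq1$, the elements of $\cO_p\setminus p\cO_p$ with $p^k\mid\alpha_2$ have measure at most $L_pp^{-k}\leq3p^{-k}$. Hence the $t\in\cP_0$ with $u\mid\alpha_2$ have measure at most $E\cdot3^{\omega(u)}/u$. So the elements of $B$ of our type lie in a set of measure at most
\begin{equation}\label{onetype}
E\sum_{u\mid q,\ u^2>q/R}\frac{3^{\omega(u)}}{u}\ll E\,R^{1/2}q^{-1/3}.
\end{equation}

\emph{Step 2: comparison of two types.} The lattice $\Lambda'$ is an invertible $\cO'$-ideal, so $\Lambda'=s\cO'$ for some $s\in\widehat K^\times$. For $t\in B$ put $t'=\gamma t/s\in\widehat{\cO'}$. Then
\[ N(t')=\frac{\covol(\cO')}{y_{x'}(t)}\leq\frac{R\covol(\cO)}{y_x(t)}=R\,N(t). \]
Let $\tilde t$ be a second element of $B$, with corresponding $\tilde\gamma$ and $\tilde t'$. Consider
\[ \beta=N(t)N(\tilde t')\,\frac{\gamma}{\tilde\gamma}=\frac{N(t)}{t}\cdot\frac{N(\tilde t')}{\tilde t'}\cdot t'\cdot\tilde t\in K^\times. \]
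Each of the last four factors lies in $\widehat\cO$ or in $\widehat{\cO'}$. Hence $\beta$ lies in the order of conductor $g=\gcd(f,f')$. Moreover,
\[ |\beta|^2=N(t)N(\tilde t')N(t')N(\tilde t)\leq X,\qquad\text{where } X=R^2|D|^{1/25}. \]

\emph{Step 3: conclusion.} Let $d$ be the discriminant of $K$.

Case 1: $g^2|d|>4X$. A non-rational element of the order of conductor $g$ has norm at least $g^2|d|/4$. So $\beta$ is rational, and only one type occurs. By \eqref{onetype},
\[ \nu(B)\ll E\,R^{1/2-5/3}\leq E/R. \]

Case 2: $g^2|d|\leq4X$. The ring $\cO_K$ has $O(X)$ elements of norm at most $X$, so $O(X)$ types occur. For each of them, $M$ is an $\cO'$-module containing $1$, and so $q\cO'\subset qM\subset\cO$. This gives $f\mid qf'$, and hence $q\geq f/g\geq\sqrt{|D|/(4X)}$. By \eqref{onetype},
\[ \nu(B)\ll E\,R^{1/2}X\Bigl(\frac{X}{|D|}\Bigr)^{1/6}=E\,R^{17/6}|D|^{-3/25}\leq E/R.\qedhere \]
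\end{proof}

\section{Dominant coordinates}

For a special point $\mathbf x=(x_1,\dots,x_n)$ put
\[ W(\mathbf x)=\max_i w(x_i),\qquad g_{\mathbf x,i}=\Bigl(y_{x_i}-\max_{l\neq i}y_{x_l}\Bigr)^+. \]
Here $(\cdot)^+$ is the positive part, and an empty maximum is $0$.

\begin{proposition}\label{leader}
There is an effective absolute constant $T_0$ with the following property. Let $\mathbf x$ be a special point with pairwise distinct coordinates, and let $T\geq\max\{n,T_0\}$. Then there is an index $i$ with $w(x_i)\geq W(\mathbf x)/T^2$ such that
\[ \text{either}\quad |D_{x_i}|<T^{80},\qquad\text{or}\quad \int_{A_{x_i}}g_{\mathbf x,i}\geq \frac{W(\mathbf x)}{T^{13}}. \]
\end{proposition}

\begin{proof}
Write $W=W(\mathbf x)$. If some coordinate of weight at least $W/T^2$ has CM field different from $K_*$, let $K$ be its field. Otherwise let $K=K_*$. Among the coordinates with field $K$, choose $x=x_i$ of largest conductor. By Lemma \ref{weight}(i) we have $w(x)\geq W/T^2$, and $w(x)=W$ if $K=K_*$.

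Assume that $|D_x|\geq T^{80}$, and put $z=T^{10}$. Call an index $l\neq i$ \emph{near} if $x_l$ is linked to $x$ by an isogeny of degree at most $z$, and \emph{far} otherwise. We claim that
\begin{equation}\label{farl}
\int_{A_x}\min\{y_x,y_{x_l}\}\ll\frac{w(x)}{T^2}\qquad\text{for every far } l.
\end{equation}
There are three cases.
\begin{itemize}
\item[(i)] If $K_{x_l}=K$, apply Proposition \ref{far} with $R=T^2$.
\item[(ii)] If $K_{x_l}\neq K$ and $K\neq K_*$, Lemma \ref{diff} gives the bound $O(T^{-20}W)=O(T^{-18}w(x))$.
\item[(iii)] If $K_{x_l}\neq K=K_*$, then $w(x_l)<W/T^2=w(x)/T^2$ by the choice of $K$. Apply Lemma \ref{unfold}(i) to $x_l$.
\end{itemize}

For near $l$, Lemma \ref{near} gives $y_x-y_{x_l}\geq y_x/z$ on $A_x(z)$. For far $l$, we use $(y_x-y_{x_l})^+=y_x-\min\{y_x,y_{x_l}\}$. Hence on $A_x(z)$ we have
\[ g_{\mathbf x,i}\geq\frac1z\Bigl(y_x-\sum_{l\text{ far}}\min\{y_x,y_{x_l}\}\Bigr). \]
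By Lemma \ref{mass}, \eqref{farl} and $n\leq T$, there are absolute constants $c_2,c_3>0$ such that
\[ \int_{A_x}g_{\mathbf x,i}\geq\frac{w(x)}{T^{10}}\Bigl(\frac{c_2}{(\log T)^2}-\frac{c_3}{T}\Bigr). \]
If $T_0$ is large, this is at least $w(x)/T^{11}\geq W/T^{13}$.
\end{proof}

A polynomial equation gives an upper bound for $g_{\mathbf x,i}$. The following notion lets us treat \eqref{main} uniformly in $\delta$.

\begin{definition}
Let $\rho$ be a positive integer. A polynomial $P$ of degree $\delta\geq1$ is called $\rho$-dominant if, for every variable $X_i$ occurring in $P$, the monomial $X_i^\delta$ occurs in $P$ and every other monomial of $P$ has degree at most $(1-1/\rho)\delta$ in $X_i$.
\end{definition}

A dnd polynomial of degree $\delta\geq1$ is $\rho$-dominant for all $\rho\geq\delta$. A non-constant polynomial of the form $\sum a_iX_i^\delta-b$ is $1$-dominant. We write $\|Q\|$ for the largest absolute value of a coefficient of $Q$.

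\begin{lemma}\label{upper}
Let $P$ be $\rho$-dominant of degree $\delta$ with at most $m$ terms, and let $X_i$ occur in $P$. Let $Q$ be a $\Qb$-linear combination of the monomials of $P$ in which $X_i^\delta$ has coefficient $1$. Then, for every special point $\mathbf x$ with $Q(\mathbf x)=0$ and every $\sigma\in G$,
\[ g_{\mathbf x,i}(\sigma)\ll 1+\frac{\rho}{\delta}\log\bigl(m\|\sigma Q\|\bigr). \]
\end{lemma}

\begin{proof}
Let $Y$ be the maximum of $1$ and the numbers $|\sigma x_l|$ with $l\neq i$. Suppose that $|\sigma x_i|\geq Y$. At $\sigma\mathbf x$, every monomial of $Q$ other than $X_i^\delta$ has absolute value at most $|\sigma x_i|^\delta(Y/|\sigma x_i|)^{\delta/\rho}$. So $1\leq m\|\sigma Q\|(Y/|\sigma x_i|)^{\delta/\rho}$, that is,
\[ \log^+|\sigma x_i|-\log Y\leq\frac{\rho}{\delta}\log\bigl(m\|\sigma Q\|\bigr). \]
This inequality also holds if $|\sigma x_i|<Y$, because $\|\sigma Q\|\geq1$. Now use \eqref{size}.
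\end{proof}

If one coefficient of $Q$ equals $1$, the finite places contribute non-negatively to $h(Q)$. Thus
\begin{equation}\label{hQ}
\int_G\log\|\sigma Q\|\,d\sigma\leq h(Q).
\end{equation}

\begin{theorem}\label{thm-height}
Let $P\in\Qb[X_1,\dots,X_n]$ be dnd with at most $m$ terms, and suppose that every variable occurs in $P$. Let $\mathbf x$ be a special point with pairwise distinct coordinates and $P(\mathbf x)=0$. Then $\max_l h(x_l)\ll n^{82}(h(P)+\log2m)$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{leader} with $T=\max\{n,T_0\}$. In the first alternative, Lemma \ref{weight}(ii) gives $W(\mathbf x)\ll T^{82}$. In the second, divide $P$ by the coefficient of $X_i^\delta$, where $\delta=\deg P$. Lemma \ref{upper} with $\rho=\delta$ and \eqref{hQ} then give $W(\mathbf x)\ll T^{13}(h(P)+\log2m)$. Finally, $h(x_l)\ll W(\mathbf x)$ by Lemma \ref{unfold}(i).
\end{proof}

\section{The number of solutions for complex coefficients}

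We now allow arbitrary complex coefficients. The main results follow by induction from the next proposition.

\begin{proposition}\label{values}
There is an effective absolute integer $T_1$ with the following property. Let $P\in\C[X_1,\dots,X_n]$ be $\rho$-dominant with at most $m$ terms, suppose that every variable occurs in $P$, and put $T=T_1m\rho$. Then there is a set $\Sigma$ of at most $T^{2481}$ singular moduli such that every special zero of $P$ with pairwise distinct coordinates has a coordinate in $\Sigma$.
\end{proposition}

\begin{proof}
We take $T_1\geq T_0$ sufficiently large. Let $\delta=\deg P$ and $R=T^{31}$, and note that $n\leq m\leq T$. First put into $\Sigma$ all singular moduli with $|D|<R^{40}$. There are at most $T^{2480}$ of them.

Let $S$ be the set of special zeros of $P$ whose coordinates are pairwise distinct and all satisfy $|D|\geq R^{40}$. The \emph{level} of $\mathbf x\in S$ is the integer $k\geq-1$ with $2^{k-1}<W(\mathbf x)\leq2^k$. For each $\mathbf x\in S$ choose an index $i(\mathbf x)$ by Proposition \ref{leader}, and put $\xi(\mathbf x)=x_{i(\mathbf x)}$. Let $\varphi_{\mathbf x}$ be equal to $g_{\mathbf x,i(\mathbf x)}$ on $A_{\xi(\mathbf x)}$ and to $0$ elsewhere. If $\mathbf x$ has level $k$, then
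\begin{equation}\label{gain}
0\leq\varphi_{\mathbf x}\leq y_{\xi(\mathbf x)},\qquad\int_G\varphi_{\mathbf x}\geq 2^{k-1}T^{-13}.
\end{equation}
It is enough to show that $\xi$ takes at most $T^{485}$ values on $S$.

\emph{Step 1: an algebraic equation of controlled height.} Let $v(\mathbf x)$ be the vector of the values at $\mathbf x$ of the monomials of $P$. Let $U_k$ be the $\Qb$-span of the $v(\mathbf x)$ for $\mathbf x\in S$ of level at most $k$. Call $k$ a \emph{jump} if $U_k\neq U_{k-1}$. There are at most $m$ jumps.

Fix a level $k$ which occurs in $S$, and an index $i$. Since $U_k\neq0$ and $U_{-2}=0$, there is a largest jump $k_0\leq k$. Then $U_k$ has a basis $v(\mathbf x^1),\dots,v(\mathbf x^r)$ with $r\leq m$, where the points $\mathbf x^s$ have level at most $k_0$.

The coefficient vector of $P$ annihilates $U_k$ and has a non-zero entry at $X_i^\delta$. By Cramer's rule, the annihilator of $U_k$ is spanned by vectors whose non-zero entries are, up to sign, $r\times r$ minors of the matrix with rows $v(\mathbf x^s)$. One of these vectors must have a non-zero entry at $X_i^\delta$. Dividing by that entry, we get a polynomial $Q$ as in Lemma \ref{upper} which vanishes at all points of $S$ of level at most $k$.

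The minors are algebraic integers, and their images under $\sigma$ have absolute value at most $m!\prod_{s,l}\max\{1,|\sigma x_l^s|\}^\delta$. By Lemma \ref{unfold}(i),
\[ h(Q)\leq\log m!+\delta\sum_{s,l}h(x^s_l)\ll m^2\delta\,2^{k_0}. \]
By Lemma \ref{upper} and \eqref{hQ}, there is therefore a function $\Psi$ on $G$, depending only on $k$ and $i$, such that
\begin{equation}\label{Psi}
\int_G\Psi\leq T^32^{k_0},\qquad \varphi_{\mathbf x}\leq\Psi\quad\text{for all }\mathbf x\in S\text{ of level $k$ with }i(\mathbf x)=i.
\end{equation}

\emph{Step 2: few levels occur.} Comparing \eqref{gain} with \eqref{Psi}, we get $2^{k-k_0}\leq2T^{16}$ for every level $k$ which occurs. Hence at most $m(16\log_2T+2)\leq T^2$ levels occur.

\emph{Step 3: few values occur at one level.} Fix $k$ and $i$. Suppose that $\xi$ takes more than $T^{482}=T^{17}R^{15}$ values on the points of level $k$ with $i(\mathbf x)=i$. A singular modulus is linked by isogenies of degree at most $R^5$ to at most $\sum_{q\leq R^5}q^2\leq R^{15}$ singular moduli, itself included. So we can choose $J=T^{17}$ of these points such that no two of their values $\xi_1,\dots,\xi_J$ are linked in this way. Let $\varphi_1,\dots,\varphi_J$ be the corresponding functions. We claim that
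\[ \int_G\min\{\varphi_s,\varphi_{s'}\}\ll\frac{2^k}{R}\qquad\text{for } s\neq s'. \]
If $\xi_s$ and $\xi_{s'}$ have the same CM field, this is Proposition \ref{far}, with $x$ the one of larger conductor. If their fields differ, one of the two fields is not $K_*$, and Lemma \ref{diff} applies.

Non-negative functions satisfy
\[ \max_s\varphi_s\geq\sum_s\varphi_s-\sum_{s<s'}\min\{\varphi_s,\varphi_{s'}\}. \]
We integrate this inequality, use \eqref{gain} and \eqref{Psi}, and divide by $2^k$. The result is
\[ T^3\geq\frac{J}{2T^{13}}-O\Bigl(\frac{J^2}{R}\Bigr)=\frac{T^4}2-O(T^3), \]
which is false when $T_1$ is large.

Summing over the levels and the indices, we see that $\xi$ takes at most $T^2\cdot T\cdot T^{482}=T^{485}$ values.
\end{proof}

\begin{theorem}\label{thm-hdnd}
Let $P\in\C[X_1,\dots,X_n]$ have at most $m$ terms, where $m\geq1$, and let $V$ be its zero set. Suppose that either
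\begin{itemize}
\item[(i)] $P$ is hdnd of degree at most $\rho$, for an integer $\rho\geq1$; or
\item[(ii)] $P=\sum_i a_iX_i^\delta-b$, and $\rho=1$.
\end{itemize}
Then the special points of $V$ are covered by at most $(T_1m\rho)^{2500n}$ linear special subvarieties contained in $V$. Every maximal special subvariety of $V$ is among them.
\end{theorem}

\begin{proof}
Identifying two variables, or substituting a constant for a variable, does not increase the degree or the number of terms. Both operations clearly preserve (ii), and identification preserves (i) by definition. Substituting a constant into a dnd polynomial leaves the top pure powers of the other variables unchanged, and it commutes with identifications of those variables. So substitution preserves (i) as well.

Put $T=T_1m\rho$ and argue by induction on $n$. If $P$ is constant, in particular if $n=0$, then $V$ is empty or equal to $\C^n$, and there is nothing to prove. Otherwise apply Proposition \ref{values} to $P$ as a polynomial in the variables which occur in it. There are at most $m$ such variables. Hence every special point of $V$ lies on one of at most $m^2+m|\Sigma|\leq T^{2500}$ hyperplanes of the form
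\[ X_i=X_l\qquad\text{or}\qquad X_i=\xi\quad(\xi\in\Sigma). \]
Each of these hyperplanes is a copy of $\C^{n-1}$ whose linear special subvarieties are linear special in $\C^n$. Applying the induction hypothesis to the restrictions of $P$, we get the required cover.

A special subvariety of $V$ is irreducible, and its special points are Zariski dense in it. So it lies in one member of the cover, and it equals that member if it is maximal.
\end{proof}

\begin{corollary}\label{cor-eq}
Equation \eqref{main} has at most $(2T_1n)^{2500n}$ non-degenerate solutions in singular moduli.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm-hdnd}(ii) with $m=n+1\leq2n$. On a linear special subvariety of positive dimension, there is a non-empty set $I$ of coordinates which are equal to one another and vary independently of the rest. If the subvariety lies in $V$, then $\sum_{i\in I}a_i=0$, so all its special points are degenerate solutions. Hence each non-degenerate solution is itself a member of the cover.
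\end{proof}

\begin{corollary}\label{cor-lin}
A linear subvariety $L\subset\C^n$ has at most $(2T_1n)^{2500n}$ maximal special subvarieties.
\end{corollary}

\begin{proof}
Let $L$ be defined by polynomials $P_1,\dots,P_r$ of degree at most $1$. Their coefficients generate a countable field over $\Qb$. Choose $\lambda_1,\dots,\lambda_r\in\C$ linearly independent over this field. Then $L$ and the zero set of $\sum_s\lambda_sP_s$ have the same algebraic points, and hence the same special subvarieties. Now apply Theorem \ref{thm-hdnd}(ii).
\end{proof}

\begin{remark}\label{optimal}
Both corollaries are optimal up to the constant in the exponent. Let $\xi_1,\dots,\xi_n$ be distinct singular moduli. The $n!$ permutations of $(\xi_1,\dots,\xi_n)$ are non-degenerate solutions of
\[ x_1+\cdots+x_n=\xi_1+\cdots+\xi_n. \]
No subsum of the coefficients vanishes. So, by the proof of Corollary \ref{cor-eq}, each of these points is a maximal special subvariety of the hyperplane.
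\end{remark}

\section{Special points on other hypersurfaces}

The estimates of Sections 2 and 3, and Proposition \ref{leader}, do not involve any equation. The shape of $P$ enters through Lemma \ref{upper}, which says that one very large coordinate forces one particular coefficient to be relatively small. This fails for general polynomials.

\begin{example}
On the hyperbola $X_1X_2=b$, a large value of $X_1$ can be compensated by a small value of $X_2$, whatever the size of $b$. Also, as noted in \cite{Bi}, the modular polynomial $\Phi_2$ has degree $4$ but only degree $3$ in each variable. Its zero set is a non-linear special curve, so the conclusion of Theorem \ref{thm-hdnd} is false for it.
\end{example}

To extend our argument to such hypersurfaces, one would need to control how closely singular moduli approach finite points, as well as the cusp. For linear equations, the remaining question is the exact constant in the exponent. We do not know whether the maximal number of non-degenerate solutions of \eqref{main} is $n^{(1+o(1))n}$.

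\end{document}
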